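\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\allowdisplaybreaks

\begin{document}
\title{Large Ground States of Nonlinear Fermionic Systems:\\ From Peierls Crystals to the Fermi Gas}
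\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study many fermions with a logarithmic or power-law attraction. On a circle at high density, for every exponent $0<p<3$ including the logarithmic case $p=1$, and for all large particle numbers, we prove that the ground state is unique up to translations and exactly periodic, with one particle per period. The proof uses no integrability and applies to general weak local attractions. For small $p$ we also treat the whole space, where the system chooses its own density. Its ground states crystallize on the line and form a homogeneous Fermi gas in every dimension $d\ge2$. In the latter case the sharp Gagliardo--Nirenberg inequality for orthonormal functions has the Thomas--Fermi constant.
\end{abstract}

\section{Introduction}

A Slater determinant of $N$ fermions is described by an element of
\[
\cP_N:=\Big\{\gamma=\sum_{i=1}^N|u_i\rangle\langle u_i|:\ u_i\in H^1,\ \langle u_i,u_j\rangle_{L^2}=\delta_{ij}\Big\},
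\]
and a mixed state by an element of
\[
\cK_N:=\{0\le\gamma\le1:\ \Tr\gamma=N,\ \Tr(-\Delta\gamma)<\infty\}.
\]
For $\gamma=\sum n_i|u_i\rangle\langle u_i|$ we write $\rho_\gamma=\sum n_i|u_i|^2$ and $\tau_\gamma=\sum n_i|\nabla u_i|^2$. A local attraction between the particles leads to the energy
\begin{equation}\label{Ep}
\cE_p(\gamma):=\Tr(-\Delta\gamma)-\int F_p(\rho_\gamma)\,dx,\qquad
F_p(t):=\frac{t^p-t}{p(p-1)},\quad F_1(t):=t\log t,
\end{equation}
where $0<p<1+2/d$. On $\R^d$ we set $e_N(p):=\inf_{\cP_N}\cE_p$.

For $p>1$ this is, after a scaling, the problem of Gontier, Lewin and Nazar \cite{GLN}, who proved the existence of ground states in a range of exponents. Chen, Guo, Luo and Yan \cite{CGLY} showed for $N=2$ that the logarithmic problem is its limit as $p\searrow1$, and they derived a sharp logarithmic Sobolev inequality. They also stressed that uniqueness and symmetry of ground states are open even for two particles.

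The main question raised in \cite{GLN} is what the ground states look like when $N$ is large. For $1<p<\min(2,1+2/d)$, their density is expected to become periodic and nonconstant if $d\le2$, and constant if $d\ge3$. For $d=1$ they are also expected to be unique. The first statement is a quantum case of the crystallization conjecture \cite{BL}; see \cite{FGLper} for a related conjecture on Lieb--Thirring optimizers.

The question can be phrased as one about a sharp inequality. By subadditivity, $e_N(p)/N$ converges to its infimum. By scaling, finding this limit amounts to finding the best constant in
\begin{equation}\label{GN}
\Tr(-\Delta\gamma)\ge c(d,p)\,N\Big(\frac1N\int_{\R^d}\rho_\gamma^p\,dx\Big)^{\frac2{d(p-1)}},\qquad \gamma\in\cP_N,\ \ N\ge1.
\end{equation}
For $p=1$ the last factor is $\exp\big(\frac2{dN}\int\rho_\gamma\log\rho_\gamma\big)$. The free Fermi gas gives
\[
c(d,p)\le c_{\rm TF}(d):=\frac{4\pi^2d}{d+2}\,|B_1|^{-2/d}.
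\]
Inequality \eqref{GN} gets stronger as $p$ grows. At $p=0$ it is the Berezin--Li--Yau inequality \cite{Ber,LY}, which holds with $c_{\rm TF}$. At $p=1+2/d$ it is the Lieb--Thirring inequality \cite{LT}, conjectured to hold with $c_{\rm TF}$ for $d\ge3$. Read and Schulz \cite{RS} proved $c(d,p)\ge(3/4)^{1/d}c_{\rm TF}(d)$. For $d=1$ and $p\ge2$ the best constant is that of one particle \cite{FGL,RS,OAI}, and for fixed $N$ the transition at $p=2$ is analyzed in \cite{CGLW}.

The physical reason for crystallization in one dimension was found by Peierls \cite{Pei} and Fr\"ohlich \cite{Fro}: a modulation at twice the Fermi momentum opens a gap and lowers the energy. This shows that the homogeneous state is not a minimizer, but it does not identify the minimizer. The exact results that we know rely on special structure. The quadratic case $p=2$ is integrable and is solved by one-gap potentials \cite{Bel}, as is a related lattice model \cite{Kri}. Perturbations of the latter are discussed in \cite{DK}. The half-filled chain was solved by Kennedy and Lieb \cite{KL}; see also \cite{LN}. At other rational fillings, Benfatto, Gentile and Mastropietro \cite{BGM} constructed local minimizers within a class of periodic fields.

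\subsection{Main results}

Our first theorem gives uniqueness and exact crystallization at high density. The density threshold does not depend on the number of particles.

\begin{thm}\label{thm1}
Let $0<p<3$. There is $\varrho_c(p)$ with the following property. Suppose that
\[
\varrho\ge\varrho_c(p),\qquad \eps:=8\exp\big(-4\pi^2\varrho^{3-p}\big),\qquad N\ge\eps^{-3},
\]
and consider $\cE_p$ on the circle of length $N/\varrho$.
\begin{enumerate}
\item[(1).] Up to translations, $\cE_p$ has exactly one minimizer $\gamma$ in $\cK_N$. Its density is smooth and has minimal period $1/\varrho$. Moreover, $\gamma$ is the projection onto the first $N$ eigenfunctions of $-\partial_x^2-F_p'(\rho_\gamma)$.
\item[(2).] Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of this operator. As $\varrho\to\infty$, uniformly in $N$ and after a translation,
\begin{gather*}
\frac{\rho_\gamma(x)}\varrho=1+2\pi^2\varrho^{3-p}\eps\,\big(\cos(2\pi\varrho x)+o(1)\big),\qquad
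\mu_{N+1}-\mu_N=(2+o(1))\,\pi^2\varrho^2\eps,\\
\frac{\cE_p(\gamma)}N=\frac{\pi^2\varrho^2}3-\frac{F_p(\varrho)}\varrho-\Big(\frac18+o(1)\Big)\pi^2\varrho^2\eps^2 .
\end{gather*}
\end{enumerate}
\end{thm}

This is a case of Theorem \ref{thmP} below, which covers general weak local attractions and includes a stability estimate that is uniform in $N$.

The difficulty is that slow deformations of a crystal cost almost nothing. An energy expansion with an error $o(\eps^2)N$ therefore cannot prove periodicity. We need a lower bound whose error vanishes on the crystal, although the crystal is not explicit. We first show that the mean field of a minimizer has size $\eps$. Its slow envelope is then governed by a Dirac operator, to which we apply the idea of \cite{KL}: square the operator and use concavity. The difference between the true energy and the Dirac energy is small, almost local and stationary at the crystal. It is therefore quadratic in the deformation, apart from one term that measures the winding of the envelope. Winding changes the number of states below the gap, as is familiar from \cite{GW}, so a small shift of the chemical potential absorbs this term.

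We next turn to the whole space. Call $\gamma_j\in\cP_{N_j}$ \emph{asymptotically minimizing} if $N_j\to\infty$ and $\cE_p(\gamma_j)=e_{N_j}(p)+o(N_j)$.

\begin{thm}\label{thm2}
Let $d=1$. There is $p_1\in(0,1)$ such that the following holds for $0<p<p_1$.
\begin{enumerate}
\item[(1).] Every asymptotically minimizing sequence crystallizes along a subsequence. That is, there is a positive nonconstant $C^2$ function $\rho_\infty$ of some period $b$, with $\int_0^b\rho_\infty=1$, and for every $R>0$ there are sets $\Omega_j\subset\R$ with $|\Omega_j|/N_j\to b$ such that
\[
\sup_{x\in\Omega_j}\ \min_{a\in\R}\ \|\rho_{\gamma_j}-\rho_\infty(\cdot+a)\|_{L^2(x-R,x+R)}\to0 .
\]
\item[(2).] $c(1,p)=c_{\rm TF}(1)\big(1-(24+o(1))\,e^{-12/p}\big)$ as $p\searrow0$.
\end{enumerate}
\end{thm}

The condition $|\Omega_j|/N_j\to b$ says that the crystal contains all but $o(N_j)$ of the particles. The new point in the proof is to remove the vacuum, which at zero pressure competes with the crystal. In higher dimensions the answer is the opposite one.

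\begin{thm}\label{thm3}
Let $d\ge2$. There is $p_d\in(0,1)$ such that $c(d,p)=c_{\rm TF}(d)$ for $0<p<p_d$. For these $p$ there is also a constant $\varrho_p>0$ such that every asymptotically minimizing sequence satisfies
\[
\int_{\R^d}\rho_{\gamma_j}\min\big(1,|\rho_{\gamma_j}-\varrho_p|^2\big)\,dx=o(N_j).
\]
\end{thm}

This strengthens the Berezin--Li--Yau inequality, and for $d\ge3$ it confirms a consequence of the Lieb--Thirring conjecture. We prove it by filling the vacuum with a Fermi sea and applying the positive-density inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}.

\begin{rem}
Our thresholds are not explicit, and we do not settle the whole-space problem for $p\ge1$, which contains the range conjectured in \cite{GLN}. On the line, the density selected by Thomas--Fermi theory corresponds to $\eps=8e^{-6/p}$. For the logarithmic problem this is about $0.02$, and our argument does not decide whether that is small enough.
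\end{rem}

Section \ref{sec2} contains the a priori estimates and constructs the periodic state. Section \ref{sec3} shows that this state is the global minimizer and proves Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec4}.

\section{Some Estimates of Weakly Coupled Systems as $\lambda\searrow0$}\label{sec2}

In this section and the next we work on $\T=\R/L\mathbb Z$ with $L=\pi N$. The mean density is then $\rho_0=1/\pi$ and the Fermi momentum is $1$. Let $I=[\rho_0/2,3\rho_0/2]$, and fix a bounded set $\mathscr F\subset C^\infty(I)$ of functions with $F''(\rho_0)=1$. For a $\pi$-periodic function $g_*$ put
\[
\cS(g,g_*):=\int_\T\min_{a\in\R}\|g-g_*(\cdot+a)\|^2_{L^2(x-\pi,x+\pi)}\,dx .
\]

\begin{thm}\label{thmP}
There are $\delta_0,\lambda_0,c>0$, depending only on $\mathscr F$, with the following property. Let
\[
F\in\mathscr F,\qquad 0<\lambda\le\lambda_0,\qquad \eps:=8e^{-4\pi/\lambda},\qquad N\ge\eps^{-3}.
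\]
Then there is $\gamma_*\in\cP_N$ with a smooth $\pi$-periodic density $\rho_*$ such that, for every continuous $\Phi$ with
\begin{equation}\label{hyp}
\Phi=\lambda F\ \text{ on } I,\qquad \Phi(t)\le\delta_0(1+t^3)\ \text{ for } t\ge0,
\end{equation}
the energy $\cE(\gamma):=\Tr(-\partial_x^2\gamma)-\int_\T\Phi(\rho_\gamma)$ satisfies
\begin{equation}\label{stab}
\cE(\gamma)\ge\cE(\gamma_*)+c\lambda^2\cS(\rho_\gamma,\rho_*)\qquad\text{for all }\gamma\in\cK_N .
\end{equation}
The minimizers of $\cE$ are exactly the translates of $\gamma_*$. The state $\gamma_*$ projects onto the first $N$ eigenfunctions of $-\partial_x^2-\Phi'(\rho_*)$. As $\lambda\searrow0$, the gap above them is $(2+o(1))\eps$, and
\[
\rho_*=\rho_0+\frac{2\eps}\lambda\big(\cos2x+o(1)\big)\ \text{ in } C^4,\qquad
\frac{\cE(\gamma_*)}N=\frac13-\pi\Phi(\rho_0)-\Big(\frac18+o(1)\Big)\eps^2 .
\]
\end{thm}

Constants and the symbol $o(1)$ are always uniform in $F$ and in $N\ge\eps^{-3}$. We take $\delta_0$ small and then $\lambda_0\ll\delta_0$.

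We begin with two reductions. Subtracting an affine function and doubling $\delta_0$, we may assume $F(\rho_0)=F'(\rho_0)=0$. Choose $r_1>0$ so that $F''\ge\frac12$ on $[\rho_0-2r_1,\rho_0+2r_1]\subset I$. Let $\tilde F$ be the extension of $F$ from this interval to $\R$ by its second-order Taylor polynomials at the endpoints. For large $C$, the function
\[
\lambda\tilde F(t)+C\delta_0\big(|t-\rho_0|-r_1\big)_+^3
\]
lies above every $\Phi$ satisfying \eqref{hyp} and agrees with it near $\rho_0$. It therefore suffices to prove the theorem for this function, which we call $\Phi$ from now on. It satisfies $\Phi''\ge\lambda/2$ and $|\Phi'(t)|\le C\delta_0(1+t^2)$.

Minimizers exist by the direct method, since $\int\rho_\gamma^3\le C\Tr((1-\partial_x^2)\gamma)$. As in \cite{EF}, this bound follows by applying $\|f\|_\infty^4\le C\|f\|_2^2\|f\|_{H^1}^2$ to $f=\gamma(\cdot,x)$ and integrating in $x$.

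The second reduction passes to potentials. Let $G$ be the Legendre transform of $\Phi$. For $|v|\le c\lambda$ we have $G(v)=\rho_0v+\lambda G_1(v/\lambda)$, where $G_1(t)=t^2/2+O(t^3)$ is smooth. Put
\[
H_v:=-\partial_x^2-1-v,\qquad \cJ(v):=\sum_{i=1}^N\mu_i(H_v)+\int_\T G(v)\,dx .
\]
We say that $\gamma$ \emph{fills} $H_v$ if it minimizes $\Tr(H_v\gamma)$ over $\cK_N$. In that case
\begin{equation}\label{fill}
\one(H_v<\mu_N)\le\gamma\le\one(H_v\le\mu_N),\qquad -\|v\|_\infty-\tfrac2N\le\mu_N\le\|v\|_\infty .
\end{equation}
Since $-\Phi(t)=\min_v(G(v)-vt)$, we have
\begin{equation}\label{dual}
\cE(\gamma)-N\ge\cJ(\Phi'(\rho_\gamma)),
\end{equation}
with equality exactly when $\gamma$ fills $H_{\Phi'(\rho_\gamma)}$. Conversely, $\cE(\gamma)-N\le\cJ(v)$ whenever $\gamma$ fills $H_v$.

We shall smooth the Fermi level on dyadic scales. Let $\omega(t)=c\exp(-1/(1-16t^2))$ for $|t|<\frac14$ and $\omega=0$ elsewhere, with $\int\omega=1$. Define
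\[
\phi_y(E):=\int(E-yt)_-\,\omega(t)\,dt,\qquad f_y:=-\phi_y' .
\]
Then $\phi_y(E)\ge E_-$, with equality for $|E|\ge y/4$. Let $\mathcal Y$ be the set of the numbers $2^j\eps\le1$, $j\ge0$; there are $O(1/\lambda)$ of them. For $y\in\mathcal Y$ and $E\ge-2$,
\begin{equation}\label{dyadic}
\phi_y(E)=\sum_{y'\in\mathcal Y,\ y'\ge y}y'\psi_{y'}(E/y').
\end{equation}
Here $\psi_{y'}=\phi_1-\phi_2\in C_c^\infty(\R)$, except at the largest scale, where it is a fixed $C_c^\infty$ function equal to $\phi_1$ on $[-4,\infty)$. Convolutions on $\T$ are taken over $|r|\le L/2$. We write $\langle t\rangle=(1+t^2)^{1/2}$ and $w_y(r):=y\langle yr\rangle^{-20}$.

\begin{lem}\label{lemscale}
Let $\psi\in C_c^\infty(\R)$, $y\in\mathcal Y$ and $\|v\|_\infty\le By$. For every $k\ge0$, the $k$-th derivative with respect to $v$ satisfies
\[
\big|D^k\psi(H_v/y)(x,x)[\eta_1,\dots,\eta_k]\big|\le C\,y^{1-k}\prod_{j=1}^k(w_y*|\eta_j|)(x),
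\]
where $C$ depends only on $\psi$, $k$ and $B$.
\end{lem}

\pf Let $\mathsf R=(H_v-y\zeta)^{-1}$, with $\zeta\notin\R$ in a bounded set. We claim that
\begin{equation}\label{res}
|\mathsf R(x,x')|\le C|\im\zeta|^{-1}e^{-cy|\im\zeta|\,|x-x'|}.
\end{equation}
The kernel of $(H_0-z)^{-1}$ is the periodization of $\frac i{2k}e^{ik|r|}$, where $k^2=1+z$ and $\im k>0$. Hence $\mathsf R_0=(H_0-iy)^{-1}$ has a kernel bounded by $Ce^{-y|r|/3}$. With $V=v+y\zeta-iy=O(y)$,
\[
\mathsf R=\mathsf R_0+\mathsf R_0V\mathsf R_0+\mathsf R_0V\mathsf RV\mathsf R_0 .
\]
The Combes--Thomas estimate \cite{CT} gives $\|e^g\mathsf Re^{-g}\|\le C/(y|\im\zeta|)$ if $|g'|\le cy|\im\zeta|$. The correspondingly weighted $L^2$ norm of $\mathsf R_0(\cdot,x)$ is $O(y^{-1/2})$. This proves \eqref{res}.

By the Helffer--Sj\"ostrand formula \cite{DS}, $\psi(H_v/y)=\frac y\pi\int\bar\partial\tilde\psi(\zeta)\,\mathsf R\,d^2\zeta$, where $\bar\partial\tilde\psi$ has compact support and vanishes to infinite order on $\R$. The $k$-th derivative of $\mathsf R(x,x)$ is a sum of terms $(\mathsf R\eta_1\mathsf R\cdots\eta_k\mathsf R)(x,x)$, so the lemma follows from \eqref{res}. \qed

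\medskip
Let $\chi_y*\eta$ be the derivative of $f_y(H_v)(x,x)$ at $v=0$ in the direction $\eta$. The kernel $\chi_y$ is real and even. By \eqref{dyadic} and Lemma \ref{lemscale},
\begin{equation}\label{chibd}
|\chi_y|\le C\sum_{y'\ge y}w_{y'} .
\end{equation}

\begin{lem}\label{lemresp}
For $y\in\mathcal Y$ we have $f_y(H_0)(x,x)=\rho_0+O(y)$ and
\begin{equation}\label{chi}
\Big\|\chi_y(r)-\frac{\cos2r}{4\pi|r|}\one_{\{1\le|r|\le1/y\}}\Big\|_{L^1}\le C .
\end{equation}
If $\|v\|_\infty\le y$ and $\gamma$ fills $H_v$, then
\begin{equation}\label{resp}
\|\rho_\gamma-\rho_0-\chi_y*v\|_\infty\le Cy .
\end{equation}
\end{lem}

\pf By \eqref{fill}, $\pm(\gamma-f_y(H_v))\le\psi(H_v/y)$ for a fixed $\psi\ge\one_{[-3,3]}$. Lemma \ref{lemscale} gives $\rho_\gamma(x)=f_y(H_v)(x,x)+O(y)$. Taking $v=0$ and a translation-invariant $\gamma$ proves the first assertion. The second-order Taylor remainder of $f_y(H_v)(x,x)$ at $v=0$ is at most $C\sum_{y'\ge y}y^2/y'\le Cy$, which proves \eqref{resp}.

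By \eqref{chibd}, the regions $|r|\le1$ and $|r|\ge1/y$ contribute $O(1)$ to \eqref{chi}. For $z=y'\zeta$, the periodic images in the free kernel add up to at most $C|\im\zeta|^{-2}(y'L)^{-1}$. Replacing $\T$ by $\R$ thus changes $\chi_y$ by $O(1/L)$ on each scale, and by $O(\eps)$ in total. On $\R$ the kernel is explicit:
\begin{align*}
\frac1\pi\int f_y(E)\,\im\Big[-\frac{e^{2ik|r|}}{4k^2}\Big]_{k^2=1+E+i0}dE
&=\frac1{2\pi}\int_0^\infty\big(1-f_y(k^2-1)\big)\frac{\sin2k|r|}k\,dk\\
&=\frac{\cos2r}{4\pi|r|}+O(y+r^{-2}).
\end{align*}
The error has a bounded integral over $1\le|r|\le1/y$. \qed

\medskip
The next lemma finds the size of a self-consistent potential. We allow a small error in the equation, which will be needed for \eqref{stab}.

\begin{lem}\label{lemapriori}
Suppose that $\gamma$ fills $H_v$ and that
\begin{equation}\label{almost}
\|v-\Phi'(\rho_\gamma)\|_\infty\le\lambda^2\|\rho_\gamma-\rho_0\|_\infty+\lambda\eps .
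\end{equation}
Then $\|v\|_\infty\le C\eps$ and $\|\rho_\gamma-\rho_0\|_\infty\le C\eps/\lambda$.
\end{lem}

\pf Let $a=\|v\|_\infty$. By \eqref{fill},
\[
\gamma\le(3a+2)(H_v+2a+2)^{-1}\le(3a+2)(-\partial_x^2+a+1)^{-1}.
\]
Hence $\rho_\gamma\le C\sqrt{1+a}$. Then \eqref{almost} gives $a\le C\delta_0(1+a)$, so $a\le C\delta_0$.

We may assume $a\ge\eps$. Choose $y\in\mathcal Y\cap[a,2a)$, and note that $\lambda\log(1/y)\le4\pi$. Lemma \ref{lemresp} gives $|\rho_\gamma-\rho_0|\le Ca\log(1/a)\le r_1$. Expanding $F'$, we obtain
\[
v=\lambda(\rho_\gamma-\rho_0)+O(\lambda a)=\re(e^{2ix}b)+O(\lambda a),
\]
where
\[
b:=\kappa*(ve^{-2ix}),\qquad \kappa(r):=\frac\lambda{4\pi|r|}\one_{\{1\le|r|\le1/y\}} .
\]
We have $\|\kappa\|_1=\frac\lambda{2\pi}\log(1/y)\le2$, and the total variation of $\kappa$ is $O(\lambda)$. Hence $a/2\le\|b\|_\infty\le2a$ and $\|b'\|_\infty\le C\lambda a$. Inserting the formula for $v$ into the definition of $b$ gives
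\[
b=\tfrac12\kappa*b+\tfrac12\kappa*(\bar be^{-4ix})+O(\lambda a).
\]
The second term is $O(\lambda a)$ by an integration by parts. Therefore $1-\frac\lambda{4\pi}\log(1/y)\le C\lambda$, that is, $y\le C\eps$. The bound on $\rho_\gamma$ follows from \eqref{resp}. \qed

\medskip
Now let $\gamma_*$ minimize $\cE$ among the states in $\cK_N$ that commute with the translation by $\pi$. Put $\rho_*=\rho_{\gamma_*}$ and $v_*=\Phi'(\rho_*)$. By averaging, every $H_v$ with $\pi$-periodic $v$ is filled by such a state. It follows from \eqref{dual} and its converse that $\gamma_*$ fills $H_{v_*}$ and
\begin{equation}\label{permin}
\cE(\gamma_*)-N=\cJ(v_*)=\min\{\cJ(v):\ v\ \text{is $\pi$-periodic}\}.
\end{equation}

\begin{lem}\label{lemper}
After a translation,
\begin{equation}\label{vstar}
v_*(x)=\eps\big(2A_0\cos2x+h_0(2x)\big),\qquad A_0=1+o(1),\qquad \|h_0\|_{C^4}\le\eps^{1/2},
\end{equation}
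where the $2\pi$-periodic function $h_0$ has no Fourier modes $\pm1$. On $\R$, the first gap of $H_{v_*}$ has endpoints $\pm\eps(1+o(1))$. Moreover, $\gamma_*=\one(H_{v_*}<0)$, and the asymptotic formulas of Theorem \ref{thmP} hold.
\end{lem}

\pf \emph{Step 1.} We first show that the higher harmonics are negligible. Lemma \ref{lemapriori} applies to $(\gamma_*,v_*)$. Write $\gamma_*=\sum n_i|u_i\rangle\langle u_i|$ with $H_{v_*}u_i=\mu_iu_i$. The vector $U=(\sqrt{n_i}u_i)_i$ is bounded and solves
\[
U_i''=-\big(1+\mu_i+\lambda F'(|U|^2)\big)U_i,\qquad |\mu_i|\le2 .
\]
Hence $|U''|$ and $|U'|$ are bounded. Differentiating the equation gives $\|\rho_*\|_{C^k}\le C_k$ for all $k$.

Each function $w=|u_i|^2$ satisfies $w'''+4(1+\mu_i+v_*)w'+2v_*'w=0$. We sum over $i$ and integrate, using $\rho_*=G'(v_*)$. With $E_*:=-\sum n_i\mu_i|u_i|^2$, this gives
\[
\rho_*''+4\rho_*+2\rho_0v_*+4v_*(\rho_*-\rho_0)-2\lambda G_1(v_*/\lambda)=4E_*+\text{const}.
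\]
The last two terms on the left are $O(\eps^2/\lambda)$. By \eqref{fill}, \eqref{dyadic} and Lemma \ref{lemscale},
\[
E_*=\phi_\eps(H_{v_*})(x,x)+O(\eps^2)=\text{const}+g*v_*+O(\eps^2/\lambda)
\]
for some kernel with $\|g\|_1\le C$. Let $\Pi$ project $L^2(0,\pi)$ onto the modes $e^{2inx}$ with $|n|\ge2$. Since $v_*=\lambda(\rho_*-\rho_0)+O(\eps^2/\lambda)$, we get
\[
\|\Pi\rho_*\|_2\le C\|\Pi v_*\|_2+C\eps^2/\lambda\le C\lambda\|\Pi\rho_*\|_2+C\eps^2/\lambda .
\]
Interpolation with the $C^k$ bounds yields $\|\Pi\rho_*\|_{C^4}\le C\eps^{7/4}$. The mean of $\rho_*$ is $\rho_0$. Therefore \eqref{vstar} holds with some $A_0\in[0,C]$.

\emph{Step 2.} We determine $A_0$. Let $0<a\le C\eps$, and let $E(k)$ be the lowest Bloch eigenvalue of $H_{2a\cos2x}$ at quasi-momentum $k=1-t\in[0,1]$. Take the Schur complement onto $e^{ikx}$ and $e^{i(k-2)x}$. It is a $2\times2$ matrix with off-diagonal entries $-a$ and diagonal entries
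\[
d_1=k^2-1-\frac{a^2}{4(1+k)}+O(a^3),\qquad d_2=d_1+4t+O(a^2).
\]
Hence
\[
E(k)=k^2-1-\frac{a^2}{4(1+k)}+2t-\sqrt{4t^2+a^2}+O\Big(a^3+\frac{a^4}{t^2+a^2}\Big).
\]
The same reduction at $k=1$ shows that the first gap has endpoints $\pm a+O(a^2)$. The first $N$ eigenvalues on $\T$ sum to $N\int_0^1E\,dk+O(1)$, and
\[
\int_0^1E\,dk=-\frac23-\frac{a^2}4\Big(\log\frac8a+\frac12\Big)+O(a^3).
\]
Also $\int_\T G(2a\cos2x)=N(\pi a^2/\lambda+o(\eps^2))$ and $4\pi/\lambda=\log(8/\eps)$. Thus, uniformly for $0\le A\le C$,
\[
\frac1N\cJ(2\eps A\cos2x)=-\frac23+\frac{\eps^2}4A^2\Big(\log A-\frac12\Big)+o(\eps^2).
\]

If $\|v\|_\infty\le C\eps$ and $\gamma$ fills $H_v$, then $|G'(v)-\rho_\gamma|\le C\eps/\lambda$ by \eqref{resp}. So dropping $h_0$ changes $\cJ(v_*)$ by at most $CN\eps^{5/2}/\lambda$. The function $A^2(\log A-\frac12)$ has its only minimum $-\frac12$ at $A=1$. Now \eqref{permin} gives $A_0\to1$ and the formula for the energy. The remaining assertions follow from $\|v_*-2\eps\cos2x\|_\infty=o(\eps)$ and Step 1. \qed

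\section{Global Minimality of the Periodic State as $\lambda\searrow0$}\label{sec3}

We now compare $v_*$ with an arbitrary potential $v=\eps u$ such that $\|u\|_\infty\le B$, where $B$ is fixed. We use the slow variable $X=\eps x$, which lives on a circle of length $\ell=\eps L\ge\eps^{-2}$. In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(dX)$, and $P=-i\partial_X$. Envelopes $A$ are complex functions of $X$, and $A'=\partial_XA$.

Two large parameters $R$ and $K$ will appear, with $K$ a power of $2$. Constants $c,C$ do not depend on them, $C_R$ may depend on $R$, and $o(1)$ refers to $\lambda\searrow0$ at fixed $R$ and $K$.

For $|s|\le\frac14$ define
\[
\cF_s(u):=\frac1\eps\Big[\int_\T G(\eps u)\,dx-\Tr\phi_\eps(H_{\eps(u+s)})\Big]+sN .
\]
Since $\phi_\eps(E)\ge E_-$, we have
\begin{equation}\label{JF}
\cJ(\eps u)\ge\eps\cF_s(u).
\end{equation}
The gradient of $\cF_s$ is $\eps^{-1}[G'(\eps u)-f_\eps(H_{\eps(u+s)})(x,x)]$. By Lemma \ref{lemper}, every translate of $v_*/\eps$ is a critical point of $\cF_s$ and gives equality in \eqref{JF}.

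Define $h:\C\to\R$ by multiplying $h_0(\arg z)$ by a fixed radial cutoff, supported in $\frac14<|z|<3$ and equal to $1$ for $\frac12\le|z|\le2$. Then $\|h\|_{C^4}\le C\eps^{1/2}$. To an envelope $A$ we associate
\[
u_1[A]:=2\re(Ae^{2ix}),\qquad u[A]:=u_1[A]+h(Ae^{2ix}).
\]
The constants of modulus $A_0$ give exactly the translates of $v_*/\eps$. We measure the deformation and the winding of $A$ by
\[
\cN(A)^2:=\|\langle P\rangle^{-1}A'\|^2+\big\||A|-A_0\big\|^2,\qquad \cI(A):=\int\im(\bar AA')\,dX .
\]

Fix an even $\Theta\in C_c^\infty(-2,2)$ with $0\le\Theta\le1$ and $\Theta=1$ on $[-1,1]$. The \emph{envelope of $u$} is $A=\Theta(P/R)(ue^{-2ix})$. It belongs to
\[
\mathcal A_R:=\{A:\ \|A\|_\infty\le B_1,\ A\ \text{has frequencies in }[-2R,2R]\},
\]
where $B_1\ge2$ depends only on $B$. For $A\in\mathcal A_R$,
\begin{equation}\label{band}
\|A(\cdot+Y)-A\|\le C\langle Y\rangle\cN(A),\qquad \|A'\|_{H^2}\le C_R\,\cN(A).
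\end{equation}

\begin{lem}\label{lemhigh}
Let $R$ be large, and let $A$ be the envelope of $u$. For $|s|\le\frac14$,
\[
\cF_s(u)\ge\cF_s(u[A])+\|u-u[A]\|^2-\Big(\frac C{\log R}+o(1)\Big)\cN(A)^2 .
\]
\end{lem}

\pf Let $m\eta:=\eta/\lambda-\chi_\eps*\eta$, and write $\nabla\cF_s(u)=mu+\mathcal R(u)$. By Lemma \ref{lemscale}, on bounded subsets of $L^\infty$,
\[
|D\mathcal R(u)\eta|\le C\eps\lambda^{-2}|\eta|+C\sum_{y\in\mathcal Y}\frac\eps y\,w_y*|\eta| .
\]
Together with \eqref{chibd}, this provides an even positive measure $\nu$, containing the unit mass at $0$, such that
\begin{equation}\label{nu}
|\mathcal R(u)-\mathcal R(\tilde u)|\le\nu*|u-\tilde u|,\qquad |m\eta|\le\lambda^{-1}\nu*|\eta|,\qquad \int\langle\eps r\rangle\,d\nu(r)\le C .
\end{equation}
For a frequency $q$ dual to $x$, put $Q=\big||q|-2\big|/\eps$. By \eqref{chi} and \eqref{chibd}, the symbol of $m$ satisfies
\begin{equation}\label{symb}
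\hat m(q)=\frac1{4\pi}\log\min(1+Q,\,1/\eps)+O(1),\qquad |\hat m(q)-\hat m(2)|\le CQ .
\end{equation}

Let $\xi=u-u[A]$, $u_1=u_1[A]$ and $\tilde h=h(Ae^{2ix})$. Then $\hat u_1=\Theta(Q/R)\hat u$. Expand $\tilde h=\sum_{n\ne\pm1}h_n(A)e^{2inx}$, where $|\nabla h_n|\le C\langle n\rangle^{-2}$. Only the $X$-frequencies of $h_n(A)$ above $1/\eps$ contribute to the range $Q\le2R$. Hence
\begin{equation}\label{hsmall}
\|\one_{\{Q\le2R\}}\tilde h\|\le C\eps\|A'\|=o(1)\cN(A).
\end{equation}
For $Q\le R$, the Fourier coefficients of $\xi$ are those of $-\tilde h$. So Taylor's formula and \eqref{nu}--\eqref{hsmall} give
\[
\cF_s(u)-\cF_s(u[A])\ge\langle\nabla\cF_s(u[A]),\xi\rangle+\Big(\frac{\log R}{8\pi}-C\Big)\|\xi\|^2-o(1)\cN(A)^2 .
\]

It remains to estimate the gradient. Fix $X$, and let $A^X$ be a constant of modulus $A_0$ nearest to $A(X)$. Subtracting $\nabla\cF_s(u[A^X])=0$, and using \eqref{nu}, $|\hat m(2)|\le C$ and $\|\nabla h\|_\infty\le\lambda$, we find
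\[
\nabla\cF_s(u[A])(X)=\big((m-\hat m(2))u_1\big)(X)+O\Big(\int|A(X+\eps r)-A^X|\,d\nu(r)\Big).
\]
By \eqref{band}, the error has norm at most $C\cN(A)$. Next, $\langle(m-\hat m(2))u_1,u-u_1\rangle\ge0$, because $\hat m\ge\hat m(2)$ wherever $\Theta(1-\Theta)\ne0$. By \eqref{symb} and \eqref{hsmall}, $\langle(m-\hat m(2))u_1,\tilde h\rangle=o(1)\cN(A)^2$. Thus
\[
\langle\nabla\cF_s(u[A]),\xi\rangle\ge-C\cN(A)\|\xi\|-o(1)\cN(A)^2,
\]
and Young's inequality finishes the proof. \qed

\medskip
The envelope is governed by the Dirac operator
\[
D_A:=2P\sigma_3-\mathbf A,\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \mathbf A=\begin{pmatrix}0&A\\ \bar A&0\end{pmatrix},
\]
acting on spinors that are multiplied by $(-1)^N$ under $X\mapsto X+\ell$. Let $\Psi_K:=\phi_1-\phi_K\in C_c^\infty(\R)$. The next lemma is a quantitative form of the concavity argument of \cite{KL}.

\begin{lem}\label{lemdirac}
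There are $c_0>0$, independent of $R$ and $K$, and a number $b_K$, bounded for fixed $K$, such that $\mathcal D_K(A):=b_K\|A\|^2-\Tr\Psi_K(D_A)$ satisfies
\[
\mathcal D_K(A)-\mathcal D_K(A_0)\ge(c_0-C_R/K)\,\cN(A)^2\qquad\text{for all }A\in\mathcal A_R .
\]
\end{lem}

\pf Write $2\phi_y(E)+E=\varphi_y(E^2)$. Then $\varphi_1'(t)=\int_0^1\omega(\theta\sqrt t)\,d\theta$ is smooth on $[0,\infty)$ and has a strictly negative derivative. Also $\varphi_1(t)=\sqrt t$ for $t\ge\frac1{16}$. By scaling, $-\varphi_y''(t)\asymp(y^2+t)^{-3/2}$. With $\alpha=\sqrt{y^2+t}$ and $\alpha'=\sqrt{y^2+t'}$, this gives
\begin{equation}\label{divided}
\frac c{\alpha^2\alpha'^2}\le-\frac{\varphi_y'(t)-\varphi_y'(t')}{t-t'}\le\frac C{y\,\alpha\alpha'}\qquad(y\ge1),
\end{equation}
since the middle term is comparable to $[\alpha\alpha'(\alpha+\alpha')]^{-1}$.

We have $\Psi_K(D_A)=k(D_A^2)$ with $k=\frac12(\varphi_1-\varphi_K)$, and
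\[
D_A^2=4P^2+A_0^2+W,\qquad W=n+2i\sigma_3\mathbf A',\qquad n:=|A|^2-A_0^2 .
\]
Let $S_t=(1-t)D_{A_0}^2+tD_A^2\ge0$. Then $1+S_t\asymp1+P^2$, with constants depending only on $B_1$. The derivative of $\Tr k(S_t)$ at $t=0$ is $b_K\int n\,dX$, where $b_K:=\tr k'(S_0)(0,0)$. In an eigenbasis of $S_t$, with eigenvalues $t_i$, the second derivative is
\[
\sum_{i,j}\frac{k'(t_i)-k'(t_j)}{t_i-t_j}|W_{ij}|^2
\le-c\Tr\big[\big((1+S_t)^{-1}W\big)^2\big]+\frac CK\Tr\big[W(1+S_t)^{-1}W\big],
\]
by \eqref{divided}. Both traces are monotone in the positive operator $(1+S_t)^{-1}$, so we may replace it by $\langle P\rangle^{-2}$ after changing the constants. Computing in Fourier space, the right side is at most
\[
-c\|\langle P\rangle^{-1}W\|^2+CK^{-1}\|W\|^2,
\]
where $W$ is now regarded as a matrix-valued function.

By \eqref{band}, $\|W\|\le C_R\,\cN(A)$. Moreover,
\[
\|n\|^2-\|\langle P\rangle^{-1}n\|^2=\frac14\int_\R e^{-|Y|}\|n(\cdot+Y)-n\|^2\,dY\le C\|\langle P\rangle^{-1}A'\|^2 .
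\]
Hence $\|\langle P\rangle^{-1}W\|\ge c\,\cN(A)$. Taylor's formula in $t$ proves the lemma. \qed

\medskip
We compare the Schr\"odinger and Dirac energies through their densities. Let $\mathcal B$ be the ball of radius $(2R+2)B_1$ in the space of $C^1$ envelopes. It contains $\mathcal A_R$ by Bernstein's inequality. Put
\[
\|\beta\|_*:=\sup_{|Y|\le\ell/2}\langle Y\rangle^{-4}\big(|\beta(Y)|+|\beta'(Y)|\big).
\]
For a $C^2$ function $z$ on $\mathcal B$, let $[z]$ be the supremum over $\mathcal B$ of the norms of $Dz$ and $D^2z$ with respect to $\|\cdot\|_*$. Its phase average is
\[
z^\circ(A):=\frac1{2\pi}\int_0^{2\pi}z(e^{i\vartheta}A)\,d\vartheta .
\]

\begin{lem}\label{lemlimit}
The function
\[
z_K(A):=\eps^{-1}\Psi_K\big(H_{\eps u_1[A]}/\eps\big)(0,0)-\tr\Psi_K(D_A)(0,0)
\]
satisfies $[z_K^\circ]=o(1)$.
\end{lem}

\pf \emph{Step 1.} We show that $z_K^\circ=o(1)$ uniformly on $2\mathcal B$. Let $\Pi=\one(|P|\le\eps^{-1/4})$, and map spinors into $L^2(\T,dx)$ by
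\[
J(a,b):=\sqrt\eps\,\big(e^{ix}\Pi a+e^{-ix}\Pi b\big),\qquad J^*J=\Pi .
\]
Write $u_1=u_1[A]$ and $\mathsf H=H_0/\eps-u_1$. Fix a purely imaginary $\zeta$ with $|\zeta|\ge4\|A\|_\infty+1$ on $2\mathcal B$. For $k=\pm1+\eps P$ we have $(k^2-1)/\eps=\pm2P+\eps P^2$. Comparing Fourier coefficients gives
\begin{align*}
(H_0/\eps-\zeta)^{-1}&=J(D_0-\zeta)^{-1}J^*+o(1),\\
(H_0/\eps-\zeta)^{-1}\eps^{-1/2}\delta&=J(D_0-\zeta)^{-1}(\delta,\delta)+o(1),
\end{align*}
in operator norm and in $L^2$ respectively, where $\delta$ is the Dirac mass at the origin.

An integration by parts gives $\|\Pi Ae^{2inx}\Pi\|=O(\eps^{3/4})$ for integers $n\ne0$. Thus $J^*u_1J=\Pi\mathbf A\Pi+o(1)$. Also $\|(1-\Pi)(D_A-\zeta)^{-1}\|=o(1)$. By the Neumann series, both displayed relations remain true for $\mathsf H$ and $D_A$ in place of $H_0/\eps$ and $D_0$. The Stone--Weierstrass theorem then gives $\psi(\mathsf H)=J\psi(D_A)J^*+o(1)$ for $\psi(E)=|E-\zeta|^2\Psi_K(E)$. Taking the expectation in $(\mathsf H-\zeta)^{-1}\eps^{-1/2}\delta$, we obtain
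\[
\eps^{-1}\Psi_K(\mathsf H)(0,0)=\sum_{i,j=1}^2\Psi_K(D_A)_{ij}(0,0)+o(1).
\]
Since $D_{e^{i\vartheta}A}=e^{i\vartheta\sigma_3/2}D_Ae^{-i\vartheta\sigma_3/2}$, the phase average removes the terms with $i\ne j$.

\emph{Step 2.} By Lemma \ref{lemscale}, the first three derivatives of the Schr\"odinger term are bounded on $2\mathcal B$, uniformly in $\lambda$, with respect to the norm $\sup\langle Y\rangle^{-5}|\beta(Y)|$. The same holds for the Dirac term. Indeed, the kernel of $(D_0-i)^{-1}$ is bounded and decays exponentially, so the proof of Lemma \ref{lemscale} applies with $y=1$.

Step 1 and Taylor's formula now show that $Dz_K^\circ$ and $D^2z_K^\circ$ are $o(1)$ on $\mathcal B$ with respect to the $C^1$ norm. If $\|\beta\|_*\le1$, we split $\beta$ by a cutoff at $|Y|\approx T$. The inner part has $C^1$ norm $O(T^4)$, and the outer part is $O(1/T)$ in the weighted norm above. Hence $[z_K^\circ]\le o(1)T^8+O(1/T)$ for every $T\ge1$. \qed

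\medskip
The following expansion is what makes the final result exact: its error vanishes on the crystal. We write $A_X=A(X+\cdot)$.

\begin{lem}\label{lemgrad}
Let $z:\mathcal B\to\R$ be $C^2$, and let $\cZ(A):=\int z(e^{2ix}A_X)\,dX$. Suppose that the restriction of $\cZ$ to real constants is stationary at $A_0$. Then there is a number $j$ with $|j|\le C[z^\circ]$ such that, for all $A\in\mathcal A_R$,
\[
|\cZ(A)-\cZ(A_0)-j\,\cI(A)|\le C_R\big([z^\circ]+\eps^2[z]\big)\big(\cN(A)^2+\ell^{-1}|\cI(A)|\big).
\]
\end{lem}

\pf Let $\beta^X=A_X-A(X)$. By Sobolev's inequality and \eqref{band},
\begin{equation}\label{sob}
\int\|\beta^X\|_*^2\,dX\le C_R\,\cN(A)^2,\qquad \int\|\alpha_X\|_*^2\,dX\le C\|\alpha\|_{H^2}^2\quad\text{for any }\alpha .
\end{equation}

Expand $z(e^{i\vartheta}A)=\sum_nz_n(A)e^{in\vartheta}$, so that $z_0=z^\circ$ and $[z_n]\le[z]$. For $n\ne0$, regard $A$ as $\R^2$-valued and extend the derivatives of $z_n$ complex-linearly. Let $\alpha=(\partial_X+2in/\eps)^{-1}A'$. Since $A\in\mathcal A_R$, we have $\|\alpha\|_{H^2}\le\eps|n|^{-1}\|A'\|_{H^2}$. Two integrations by parts give
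\[
\int e^{2inx}z_n(A_X)\,dX=\frac\eps{2in}\int e^{2inx}D^2z_n(A_X)[A'_X,\alpha_X]\,dX .
\]
By \eqref{sob}, these terms add up to at most $C_R\,\eps^2[z]\,\cN(A)^2$.

For constants, $\cZ=\ell z^\circ$. Hence $z^\circ(|A(X)|)=z^\circ(A_0)+O\big([z^\circ](|A(X)|-A_0)^2\big)$. We expand $z^\circ(A_X)$ at the constant $A(X)$ and use phase invariance:
\[
z^\circ(A_X)=z^\circ(A_0)+A_0^{-1}Dz^\circ(A_0)\big[\overline{A(X)}\beta^X\big]
+O\Big([z^\circ]\big(\|\beta^X\|_*^2+(|A(X)|-A_0)^2\big)\Big).
\]
The middle term integrates to $A_0^{-1}Dz^\circ(A_0)[\Gamma]$, where $\Gamma(Y)=\int\overline{A(X)}\beta^X(Y)\,dX$. This function satisfies $\Gamma(0)=0$, $\Gamma'(0)=i\cI(A)$ and $|\Gamma''|\le\|A'\|^2$. With $\sigma(Y)=\frac\ell{2\pi}\sin\frac{2\pi Y}\ell$, it follows that
\[
\|\Gamma-i\cI(A)\sigma\|_*\le C\big(\|A'\|^2+\ell^{-1}|\cI(A)|\big).
\]
The lemma holds with $j=A_0^{-1}Dz^\circ(A_0)[i\sigma]$. \qed

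\begin{lem}\label{lemkey}
For every $B$ there is $c_1>0$ such that, for small $\lambda$ and $\|v\|_\infty\le B\eps$,
\[
\cJ(v)\ge\cJ(v_*)+c_1\cS(v,v_*).
\]
\end{lem}

\pf \emph{Step 1.} We claim that, for $A\in\mathcal A_R$,
\begin{equation}\label{step1}
\cF_0(u[A])-\cF_0(u[A_0])\ge c_0\cN(A)^2-\Big(\frac{C_R}K+o(1)\Big)\big(\cN(A)^2+|\cI(A)|\big).
\end{equation}
Since $\phi_\eps=\phi_{K\eps}+\eps\Psi_K(\cdot/\eps)$, the density of $\cF_0(u)$ with respect to $dX$ is
\[
\eps^{-2}\big[G(\eps u)-\phi_{K\eps}(H_{\eps u})(x,x)\big]-\eps^{-1}\Psi_K(H_{\eps u}/\eps)(x,x).
\]
Expand the first term to second order at $u=0$. Its Taylor polynomial integrates to
\[
\text{const}+c_K\int u\,dX+\tfrac12\langle u,m_Ku\rangle,\qquad m_K\eta:=\eta/\lambda-\chi_{K\eps}*\eta,
\]
where $c_K=O(K)$ by Lemma \ref{lemresp}. Let $r_K(u)$ be the Taylor remainder at $x=0$. By \eqref{dyadic} and Lemma \ref{lemscale}, its first three derivatives, with respect to the norm $\sup\langle Y\rangle^{-8}|\eta|$, are bounded by
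\[
C_R\Big(\frac\eps{\lambda^2}+\sum_{y\ge K\eps}\frac\eps y\Big)\le\frac{C_R}K+o(1).
\]

Up to a constant, $\cZ(A):=\cF_0(u[A])-\mathcal D_K(A)$ therefore has the form required in Lemma \ref{lemgrad}, with $u=u[A]$ and
\begin{align*}
z(A)={}&c_Ku(0)+\tfrac12u(0)(m_Ku)(0)+r_K(u)-b_K|A(0)|^2\\
&-\eps^{-1}\Psi_K(H_{\eps u}/\eps)(0,0)+\tr\Psi_K(D_A)(0,0).
\end{align*}
It is stationary at $A_0$, because $u[A_0]$ is critical for $\cF_0$ and by the choice of $b_K$. We have $[z]=O(1/\lambda)$. Replacing $u[A]$ by $u_1[A]$ changes $z$ by $O(\eps^{1/2}/\lambda)$ in the seminorm $[\,\cdot\,]$.

After this replacement the linear term has phase average zero, and the second line is $-z_K$. The quadratic term has phase average
\[
\hat m_K(2)|A(0)|^2-\re\overline{A(0)}\int\chi_{K\eps}(r)e^{2ir}\big(A(\eps r)-A(0)\big)\,dr .
\]
By \eqref{chibd}, the last part is a quadratic form bounded by $CK^{-1}\|A\|_*^2$. With Lemma \ref{lemlimit}, we conclude that
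\[
\big[z^\circ-(\hat m_K(2)-b_K)|A(0)|^2\big]\le C_R/K+o(1).
\]
Stationarity at $A_0$ forces the same bound on $|\hat m_K(2)-b_K|$, and hence on $[z^\circ]$. Lemmas \ref{lemdirac} and \ref{lemgrad} now give \eqref{step1}.

\emph{Step 2.} We relate the winding to the particle number. We have
\[
\partial_s\cF_s(u[A])=-\mathcal C_s(A),\qquad \mathcal C_s(A):=\Tr f_\eps\big(H_{\eps(u[A]+s)}\big)-N .
\]
The density of $\mathcal C_s$ at the origin is the sum of a constant, the term $(\chi_\eps*u[A])(0)$, and a remainder whose seminorm is at most $C_R\sum_y\eps/y\le C_R$. The contribution of $u_1[A]$ to the middle term has phase average zero. So this density $z$ satisfies $[z]=O(1/\lambda)$ and $[z^\circ]\le C_R$. Because of the gap, $\mathcal C_s$ vanishes on constants near $A_0$. Lemma \ref{lemgrad} gives
\[
|\mathcal C_s(A)-j_s\cI(A)|\le C_R\big(\cN(A)^2+\ell^{-1}|\cI(A)|\big).
\]

To find $j_s$, take $A=A_0e^{2\pi iX/\ell}$. Then $\cI(A)=2\pi A_0^2$, $\cN(A)^2\le C/\ell$, and $\eps u[A]=v_*((1+\frac1N)x)$. This potential has $N+1$ periods on $\T$, and its first gap differs from that of $v_*$ by $O(1/N)$. Hence $\mathcal C_s(A)=1$, and $j_s=\frac1{2\pi}+o(1)$ uniformly in $s$. For $0<s_0\le\frac14$ and $s=-s_0\operatorname{sgn}\cI(A)$, we obtain
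\begin{equation}\label{step2}
\cF_s(u[A])\ge\cF_0(u[A])+\tfrac17s_0|\cI(A)|-C_Rs_0\,\cN(A)^2 .
\end{equation}

\emph{Step 3.} Let $A$ be the envelope of $u=v/\eps$. We combine \eqref{JF}, Lemma \ref{lemhigh}, \eqref{step2} and \eqref{step1}. First choose $R$ so that $C/\log R\le c_0/8$. Then choose $s_0$ so that $C_Rs_0\le c_0/8$, and $K$ so that $C_R/K\le\min(c_0,s_0)/8$. For small $\lambda$, the terms containing $|\cI(A)|$ have a nonnegative sum, and
\[
\eps^{-1}\big(\cJ(v)-\cJ(v_*)\big)\ge\|u-u[A]\|^2+\tfrac12c_0\,\cN(A)^2 .
\]
On $(x-\pi,x+\pi)$, compare $v$ with the translate $\eps u[A^X]$ of $v_*$. By \eqref{band}, $\eps^{-1}\cS(v,v_*)\le C\big(\|u-u[A]\|^2+\cN(A)^2\big)$. \qed

\subsection{Proofs of Theorems \ref{thmP} and \ref{thm1}}

\noindent\textbf{Proof of Theorem \ref{thmP}.} By Lemma \ref{lemper}, only \eqref{stab} and uniqueness remain. Define $\cS_n(\rho)$ by replacing $\min_a(\cdots)$ in $\cS(\rho,\rho_*)$ with
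\[
-\frac1n\log\Big(\frac1\pi\int_0^\pi e^{-n(\cdots)}\,da\Big).
\]
Then $\cS_n\ge\cS(\cdot,\rho_*)$, and $\cS_n\to\cS(\cdot,\rho_*)$ uniformly on bounded sets as $n\to\infty$. The functional $\cS_n$ is $C^1$, and its gradient is bounded pointwise by $C(\|\rho-\rho_0\|_\infty+\eps/\lambda)$.

Let $\gamma_n$ minimize $\cE(\gamma)-c\lambda^2\cS_n(\rho_\gamma)$ over $\cK_N$. By the first-order condition, it fills $H_v$ with $v=\Phi'(\rho_{\gamma_n})+c\lambda^2\nabla\cS_n(\rho_{\gamma_n})$. For small $c$ this satisfies \eqref{almost}. Lemma \ref{lemapriori} gives $\|\Phi'(\rho_{\gamma_n})\|_\infty\le B\eps$ with a fixed $B$. By \eqref{dual}, Lemma \ref{lemkey} and $\Phi''\ge\lambda/2$,
\[
\cE(\gamma_n)\ge\cE(\gamma_*)+\tfrac14c_1\lambda^2\cS(\rho_{\gamma_n},\rho_*).
\]
Take $c\le c_1/4$. For any $\gamma\in\cK_N$,
\[
\cE(\gamma)-c\lambda^2\cS(\rho_\gamma,\rho_*)\ge\liminf_{n\to\infty}\big[\cE(\gamma_n)-c\lambda^2\cS_n(\rho_{\gamma_n})\big]\ge\cE(\gamma_*),
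\]
which is \eqref{stab}.

If $\gamma$ is a minimizer, then $\rho_\gamma$ is a translate of $\rho_*$ on every interval of length $2\pi$, and hence on $\T$. After a translation, equality in \eqref{dual} shows that $\gamma$ fills $H_{v_*}$. The gap then forces $\gamma=\gamma_*$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}.} Dilate the circle by the factor $\pi\varrho$. Up to a multiple of $N$, the energy $\cE_p$ becomes $\pi^2\varrho^2\cE$, where
\[
\Phi=\lambda F,\qquad F=\pi^{p-2}F_p,\qquad \lambda=\varrho^{p-3}/\pi .
\]
We have $F''(1/\pi)=1$ and $F(t)\le C(1+t^3)$, and $\lambda\to0$ as $\varrho\to\infty$. All assertions follow from Theorem \ref{thmP}. \qed

\section{Large Ground States in the Whole Space}\label{sec4}

In this section $0<p<1$. We first remove the vacuum from a state on the line and reduce Theorem \ref{thm2} to Theorem \ref{thmP}.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.} Up to a dilation, a positive factor and a multiple of $N$, the energy $\cE_p$ equals
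\[
\cG(\gamma):=\Tr(-\partial_x^2\gamma)+\kappa\int_\R(\pi\rho_\gamma)^p\,dx,\qquad \kappa:=\frac2{3\pi(1-p)} .
\]
Let $\mu=\inf_N\inf_{\cP_N}\cG/N$. A finite-rank operator $0\le\gamma\le1$ is a convex combination of projections, and $\cG$ is concave. Hence $\cG(\gamma)\ge\mu\Tr\gamma$ for such operators as well. The Thomas--Fermi energy per particle,
\[
\mu_{\rm TF}(\varrho)=\frac{\pi^2}3\varrho^2+\kappa\pi^p\varrho^{p-1},
\]
has a nondegenerate minimum at $\rho_0=1/\pi$, and $\mu\le\mu_{\rm TF}(\rho_0)=1+O(p)$. Below, $\eta_p$ denotes quantities that tend to $0$ with $p$, and constants do not depend on $p$.

\emph{Step 1.} We collect what is needed on the circle. Let $r_0=\rho_0/4$. Put $g(t)=\kappa(\pi t)^p$ for $t\ge r_0$, and continue $g$ by its tangent line on $[0,r_0]$. Then $g$ is concave and $0\le g'\le Cp$. On a circle of length $M/\varrho$, where $|\pi\varrho-1|\le\frac1{10}$ and $M$ is large, consider
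\[
\tilde\cG(\gamma):=\Tr(-\partial_x^2\gamma)+\int g(\rho_\gamma)\,dx,\qquad \gamma\in\cK_M .
\]
After a dilation by $\pi\varrho$ and the subtraction of a constant from $g$, Theorem \ref{thmP} applies for small $p$, with
\[
\lambda=\frac{2\pi p}3(\pi\varrho)^{p-3},\qquad F(t)=\frac{1-(\pi t)^p}{\pi^2p(1-p)} .
\]
These functions $F$ are bounded in $C^\infty(I)$. With $\eps(\varrho)=8e^{-4\pi/\lambda}$, we get
\begin{equation}\label{ringmin}
\frac{\min\tilde\cG}M=\mu_{\rm TF}(\varrho)-\Big(\frac18+\eta_p\Big)(\pi\varrho)^2\eps(\varrho)^2,\qquad \min\tilde\cG\ge\mu M-C .
\end{equation}
The second bound follows by cutting the minimizer open with a cutoff of unit width.

Let $\mathcal X(\gamma)=\tilde\cG(\gamma)-\min\tilde\cG$ and $S=\{\rho_\gamma<r_0\}$. We claim that
\begin{equation}\label{holes}
\int_S(1+\tau_\gamma)\,dx\le C\mathcal X(\gamma).
\end{equation}
Hypothesis \eqref{hyp} still holds if we add to $\Phi$ a bump of height $\delta_0/2$ that is constant on $[0,0.3\rho_0]$ and supported in $[0,\rho_0/2)$. This changes neither the minimizer nor the minimum, so $|S|\le C\mathcal X(\gamma)$.

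Next let $H=-\partial_x^2+g'(\rho_\gamma)$, whose $M$-th eigenvalue is at most $3$. Let $\gamma_1$ minimize $\Tr(H\,\cdot)$ over $\cK_M$. By the concavity of $g$,
\[
\mathcal X(\gamma)\ge\tilde\cG(\gamma)-\tilde\cG(\gamma_1)\ge\Tr H(\gamma-\gamma_1)\ge\Tr(H-3)_+\gamma .
\]
With $\Pi=\one(H\le4)$ we have $\tau_\gamma\le2\tau_\Pi+2\tau_{\Pi^\perp\gamma\Pi^\perp}$. Here $\tau_\Pi\le C$, because $\Pi$ is bounded from $L^2$ to $H^2$. The second term has integral at most $C\Tr(H-3)_+\gamma$. This proves \eqref{holes}.

\emph{Step 2.} Let $\gamma\in\cP_N$ run through an asymptotically minimizing sequence, so that $\cG(\gamma)=\mu N+o(N)$. Write $\rho=\rho_\gamma$. Let $\theta(t)$ be $0$ for $t\le\sqrt p$, equal to $t$ for $t\ge\sqrt{r_0}$, and affine in between. Multiply all orbitals by $\theta(\sqrt\rho)/\sqrt\rho\le1$. They now vanish on $\{\rho\le p\}$. Collapsing this set, we obtain a state $0\le\tilde\gamma\le1$ on a circle of length $\tilde L=|\{\rho>p\}|$.

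The state is unchanged where $\rho\ge r_0$. The set $\{p<\rho<r_0\}$ corresponds to $S=\{\rho_{\tilde\gamma}<r_0\}$, and there
\[
\rho=\rho_{\tilde\gamma}+\eta_p,\qquad \kappa(\pi\rho)^p=g(\rho_{\tilde\gamma})+\eta_p,\qquad \tau_{\tilde\gamma}\le(1+\eta_p)\tau_\gamma .
\]
Where $\rho\le p$, we have $\kappa(\pi\rho)^p\ge\kappa p^{p-1}\rho\ge(\mu+1)\rho$. Therefore
\begin{equation}\label{surgery}
o(N)\ge\tilde\cG(\tilde\gamma)-\mu\Tr\tilde\gamma+\int_{\{\rho\le p\}}\rho\,dx-\eta_p\int_S(1+\tau_{\tilde\gamma})\,dx .
\end{equation}

Since $\cG(\gamma)\le2N$, we have $\tilde L+\int\tau_{\tilde\gamma}\le CN$ and $\Tr\tilde\gamma=(1-\eta_p)N$. Multiplying $\tilde\gamma$ by $1-O(1/N)$, we may assume that its trace is an integer $M$; this preserves \eqref{surgery}. Let $\varrho=M/\tilde L$. The kinetic energy is at least the sum of the first $M$ free eigenvalues, and $g\ge\frac2{3\pi}-\eta_p$. So \eqref{surgery} gives, for large $N$,
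\[
\frac{\pi^2}3\varrho^2+\frac2{3\pi\varrho}\le1+\eta_p .
\]
Hence $\varrho=\rho_0+\eta_p$, and Step 1 applies. By \eqref{holes} and \eqref{surgery}, for small $p$,
\[
o(N)\ge\big(\min\tilde\cG-\mu M\big)+\tfrac12\mathcal X(\tilde\gamma)+\int_{\{\rho\le p\}}\rho\,dx .
\]
By \eqref{ringmin}, each of the three terms is $o(N)$. In particular $|S|=o(N)$ and $M=N-o(N)$.

\emph{Step 3.} Along a subsequence, $\varrho\to1/b$, and the densities of the minimizers of $\tilde\cG$ converge in $C^2_{\rm loc}$ to a $b$-periodic function $\rho_\infty$. By Theorem \ref{thmP}, it is positive and nonconstant, and it has mass $1$ per period.

Fix $R$. By \eqref{stab} and \eqref{holes}, the integrand of $\cS$ and the function $\one_S(1+\tau_{\tilde\gamma})$ have integrals $o(N)$. By Chebyshev's inequality, for all $x$ outside a set of measure $o(N)$, their integrals over $(x-R-2b,x+R+2b)$ tend to $0$ uniformly. Consider such an $x$.

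A zero of $\rho_{\tilde\gamma}$ would contribute at least $r_0$ to the second integral within unit distance. Thus $(x-R,x+R)$ contains no zero and comes from an interval of the line, on which $\rho-\rho_{\tilde\gamma}\to0$ in $L^2$. The first integral provides a chain of windows covering this interval, on each of which $\rho_{\tilde\gamma}$ is close to a translate of $\rho_\infty$. Consecutive windows can be chosen to overlap by more than a period, so these translates are close to each other. Since $\tilde L/N\to b$, this proves (1).

Finally, $\min\tilde\cG/M\to\mu\le\mu_{\rm TF}(\rho_0)$. By \eqref{ringmin}, $|1/b-\rho_0|\le C\eps(1/b)\le Ce^{-5/p}$, and therefore $\eps(1/b)=(8+\eta_p)e^{-6/p}$. We use \eqref{ringmin} along the sequence for a lower bound, and at $\varrho=\rho_0$ for an upper bound. The result is
\[
\mu=\mu_{\rm TF}(\rho_0)-(8+\eta_p)e^{-12/p}.
\]
Optimizing over dilations gives $c(1,p)/c_{\rm TF}(1)=\big(\mu/\mu_{\rm TF}(\rho_0)\big)^{(3-p)/(1-p)}$, which proves (2). \qed

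\subsection{Proof of Theorem \ref{thm3}}

Let $d\ge2$. In this subsection $H=-\Delta-1$ on $\R^d$, and
\[
\Pi=\one(H\le0),\qquad \rho_0=\Pi(x,x),\qquad P_0=H_-(x,x)=\frac{2\rho_0}{d+2}.
\]
We use the main theorem of \cite{FLLS} in the following form. There is $K_d>0$ such that, if $0\le\gamma'\le1$ and $|H|^{1/2}(\gamma'-\Pi)|H|^{1/2}$ is trace class, then
\begin{equation}\label{flls}
\Tr H(\gamma'-\Pi)\ge K_d\int_{\R^d}T(\rho_{\gamma'}/\rho_0)\,dx,\qquad T(t):=t^{1+\frac2d}-1-\Big(1+\frac2d\Big)(t-1).
\end{equation}
Here the trace is taken in the sense of quadratic forms.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm3}.} Let $\gamma\in\cP_N$ and $\rho=\rho_\gamma$. By approximation, we may assume that the orbitals belong to $C_c^\infty(\R^d)$.

\emph{Step 1.} We begin with a local form of the Berezin--Li--Yau argument. Since $\gamma^2=\gamma$,
\[
\Tr H_-\gamma=\int_{\R^d}\Big(2\re\big\langle H_-^{1/2}\delta_x,H_-^{1/2}\gamma\delta_x\big\rangle-\|H_-^{1/2}\gamma\delta_x\|_2^2\Big)dx .
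\]
We have $\|H_-^{1/2}\delta_x\|_2^2=P_0$ and $\|H_-^{1/2}\gamma\delta_x\|_2^2\le\rho(x)$. Hence
\begin{equation}\label{first}
\Tr H\gamma+\int_{\R^d}\min\big(P_0,2\sqrt{P_0\rho}\big)\,dx\ge\Tr H_+\gamma .
\end{equation}

\emph{Step 2.} We fill the region of low density. Localization along level sets of the density is also used in \cite{SS}. Let $r=P_0/32$ and $S=\{r<\rho<2r\}$. Choose smooth functions $\xi_1,\xi_2$ of $\rho$ with $\xi_1^2+\xi_2^2=1$, such that $\xi_2=1$ for $\rho\le r$ and $\xi_1=1$ for $\rho\ge2r$. Put
\[
\gamma'=\xi_1\gamma\xi_1+\xi_2\Pi\xi_2 .
\]
Then $0\le\gamma'\le1$, and $\rho_{\gamma'}=\rho$ where $\rho\ge2r$. The trace class condition holds because $1-\xi_2\in C_c^\infty$. A direct computation and the IMS formula give
\begin{align*}
\Tr H(\xi_2\Pi\xi_2-\Pi)&=P_0\int\xi_1^2+\rho_0\int|\nabla\xi_2|^2,\\
\Tr H\xi_1\gamma\xi_1&\le\Tr H\gamma+\int\xi_2^2\rho+\int\rho\big(|\nabla\xi_1|^2+|\nabla\xi_2|^2\big).
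\end{align*}
Since $|\nabla\sqrt\rho|^2\le\tau_\gamma$, the gradient terms are at most $C\int_S\tau_\gamma$. Splitting $\gamma$ with the projection $\one(H\le1)$, as in the proof of \eqref{holes}, gives $\int_S\tau_\gamma\le C|S|+C\Tr H_+\gamma$. So \eqref{flls} yields
\begin{equation}\label{second}
\Tr H\gamma+\int\big(P_0\xi_1^2+\xi_2^2\rho\big)+C|S|+C\Tr H_+\gamma\ge K_d\int_{\{\rho\ge2r\}}T(\rho/\rho_0).
\end{equation}

\emph{Step 3.} Add $1-\theta$ times \eqref{first} to $\theta$ times \eqref{second}, where $\theta=\theta(d)>0$ is small. The terms $\Tr H_+\gamma$ can then be dropped. With $t_0=2r/\rho_0<1$, we obtain
\[
\Tr H\gamma+P_0\int_{\R^d}\Xi(\rho/\rho_0)\,dx\ge0,\qquad
\Xi(t):=\begin{cases}\frac34\sqrt{t/t_0},&t<t_0,\\[1mm] 1-c\,T(t),&t\ge t_0,\end{cases}
\]
for some $c=c(d)>0$. Here we used $2\sqrt{P_0\rho}=\frac12P_0\sqrt{t/t_0}$ for $t=\rho/\rho_0$.

Let $\Xi_p(t)=(t^p-pt)/(1-p)$, and suppose $p\le\frac12$ and $t_0^p\ge\frac78$. For $t<t_0$ we have $\Xi_p(t)\ge t^p\ge\frac78\sqrt{t/t_0}$. On $[t_0,\infty)$, the functions $\Xi_p$ and $\Xi$ agree to first order at $t=1$, and
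\[
-\Xi_p''(t)=pt^{p-2}\le\tfrac c2\,T''(t)
\]
if $p$ is small. Hence $\Xi_p(t)-\Xi(t)\ge c'\,t\min(1,|t-1|^2)$ for all $t\ge0$. We conclude that
\begin{equation}\label{final}
\Tr(-\Delta\gamma)+\frac{2\big(\rho_0^{1-p}\int\rho^p-N\big)}{(d+2)(1-p)}\ge\frac d{d+2}N+c''\int\rho\min\big(1,|\rho-\rho_0|^2\big).
\end{equation}

Dilate $\gamma$ so that $\rho_0^{1-p}\int\rho^p=N$. Since $c_{\rm TF}(d)\rho_0^{2/d}=\frac d{d+2}$, inequality \eqref{final} gives \eqref{GN} with the constant $c_{\rm TF}(d)$. This constant is sharp, as one sees from the first $N$ Dirichlet eigenfunctions of a cube, Weyl's law and H\"older's inequality.

The left side of \eqref{final} is $\cE_p$, up to a fixed dilation, a positive factor and a multiple of $N$. By sharpness, its infimum per particle is $\frac d{d+2}$. The last term of \eqref{final} is therefore $o(N)$ along every asymptotically minimizing sequence. \qed

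\end{document}
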